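\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\begin{document}
\numberwithin{Th}{section}
\setcounter{section}{-1}
\numberwithin{equation}{section}

\title[Generic Koopman representations of amenable groups]{Generic probability preserving actions of amenable groups: commutant and irreducibility of the Koopman representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a countable amenable group has a free probability preserving action whose Koopman representation is irreducible on the zero mean functions if and only if the group is ICC. Such actions are then generic, and some of them are mixing. This is deduced from a description of the commutant of the generic Koopman representation, valid for all amenable groups that are not virtually FC. Each of these groups also has mixing actions with a homogeneous spectrum of any finite multiplicity.
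\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. By an \emph{action} of $G$ we always mean a measure preserving action $T=(T_g)_{g\in G}$ on a standard non-atomic probability space $(X,\mu)$. Its Koopman representation
$$
U_T(g)f:=f\circ T_g^{-1}
$$
is considered on the space $L^2_0(X,\mu)$ of functions with zero integral, and is extended linearly to the group algebra $\CC G$. For Abelian $G$, the least redundant behavior possible for $U_T$ is a simple spectrum, and the generic $\Z$-action has it \cite{KS}. For non-Abelian $G$ one can hope for much more. This paper is devoted to
\begin{enumerate}
\item[({\bf Pr})] {\it the problem of finding the groups that have a faithful action with irreducible Koopman representation}.
\end{enumerate}

The question of when $U_T$ is irreducible is discussed in Glasner's book \cite{Gl}. It was posed as an open problem by Vershik \cite[Problem~4]{V}, who remarked that examples are rare (see also \cite[\S2.3]{DG}). Known examples come from dense subgroups of $\Aut(X,\mu)$ \cite{Gl}, among which are the non-Abelian free groups \cite{Pra}, and from some totally non-free actions \cite{V}. There is a larger literature on quasi-invariant measures (see \cite{BM}, \cite{DG}, \cite{Du}, \cite{DD} and references therein). It concerns irreducibility on the whole of $L^2$, which is incompatible with an invariant probability in the measure class.

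We solve (Pr) for amenable groups. A group is called \emph{ICC} if it is non-trivial and all its conjugacy classes other than $\{1\}$ are infinite.

\begin{Th}\label{MainTh}
For a countable amenable group $G$, the following are equivalent:
\begin{enumerate}
\item[(i)] $G$ is ICC;
\item[(ii)] $G$ has a faithful action with irreducible Koopman representation;
\item[(iii)] $G$ has a free mixing action with irreducible Koopman representation;
\item[(iv)] the Koopman representation of a generic $G$-action is irreducible.
\end{enumerate}
\end{Th}

The theorem applies, for instance, to the lamplighter group, to the Baumslag--Solitar group $BS(1,2)$, to $\Z^2\rtimes\Z$ defined by a hyperbolic matrix and to all infinite simple amenable groups. It implies that a generic action of such a group is prime and has trivial centralizer and two-fold minimal self-joinings. By contrast, a generic transformation has roots of all orders \cite{Ki}. We also obtain irreducible Koopman representations for a class of non-amenable groups (Corollary~\ref{Resid}), but we do not solve (Pr) for all of them.

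Theorem~\ref{MainTh} is derived from a general result. Let $G$ be a normal subgroup of a countable amenable group $\Gamma$. Denote by $\Delta$ the set of $\gamma\in\Gamma$ whose \emph{$G$-class} $\{g\gamma g^{-1}\mid g\in G\}$ is finite. It is a normal subgroup of $\Gamma$, and $\Delta\cap G$ is the FC-center of $G$. The sums over finite $G$-classes span a $*$-algebra $\mc Z$, which consists of all elements of $\CC\Gamma$ commuting with $G$. Hence the commutant $U_T(G)'$ contains $U_T(\mc Z)$ for every $\Gamma$-action $T$. We show that generically these operators generate the commutant, provided that
\begin{equation}\label{FC}
\text{the FC-center of $G$ has infinite index in $G$.}
\end{equation}
A finitely generated group satisfies (\ref{FC}) exactly when it is not virtually Abelian.

\begin{Th}\label{CommTh}
Let $G$ be a normal subgroup of a countable amenable group $\Gamma$ and let {\rm(\ref{FC})} hold. Then the $\Gamma$-actions $T$ with
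$$
U_T(G)'=U_T(\mc Z)''
$$
form a dense $G_\delta$ in the space of all $\Gamma$-actions. Some of them are free and mixing.
\end{Th}

A unitary representation has a \emph{simple spectrum} if its commutant is Abelian. It has a \emph{homogeneous spectrum of multiplicity $N$} if it is a sum of $N$ copies of a representation with a simple spectrum. Rokhlin's problem on ergodic actions with a homogeneous spectrum was solved by Ageev \cite{A} for $\Z$ (see also \cite{D}, and \cite{Ti2} for mixing examples) and by Danilenko and Solomko \cite{DS} for all infinite countable Abelian groups. Here is a non-Abelian counterpart.

\begin{Th}\label{HomTh}
Let a countable amenable group $G$ satisfy {\rm(\ref{FC})}. Then a generic $G$-action has a simple spectrum. For each $N\geqslant1$, there is a free mixing $G$-action with a homogeneous spectrum of multiplicity $N$.
\end{Th}

Our starting point is Ageev's method in the form given to it in \cite{DS}. One places $G$ inside an auxiliary group $\Gamma$ and studies a generic $\Gamma$-action. The relations of $\Gamma$ bound the commutant of $U_T(G)$ from below, and Baire category bounds it from above. In \cite{DS} the upper bound is supplied by a free model with a pure point spectrum. A non-Abelian group need not have such a model, and when it has one the spectrum is not simple. We use instead a sequence of approximate models, made of randomly placed towers whose shapes are given by non-commutative Riesz products.

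Several other ideas are borrowed. The link between towers and Riesz products is familiar from rank-one transformations \cite{Bo}. Lemma~\ref{Riesz} resembles Popa's local quantization principle \cite[Appendix]{Po}, but we need indicators of finite sets in place of projections. Lemma~\ref{Mean} is a variant of the construction of super-switching elements in \cite{FHTV}. The towers form a random version of the Ornstein--Weiss quasi-tilings \cite{OW}, in the spirit of \cite{Li}. Mixing is obtained with the help of Tikhonov's leash topology \cite{Ti1}.

\section{Non-commutative Riesz products}\label{RieszSec}

In Sections~\ref{RieszSec}--\ref{GenSec} the groups $G\subset\Gamma$ are as in Theorem~\ref{CommTh}. The present section contains the algebraic part of the proof.

Let $M$ be the von Neumann algebra of $\Gamma$, acting on $\ell^2(\Gamma)$ by left convolution, and let $L(G)\subset M$ be the subalgebra generated by $G$. We write $\tau$ for the canonical trace, $\|x\|$ for the operator norm and $\|x\|_p:=\tau(|x|^p)^{1/p}$. Thus $\CC\Gamma\subset M\subset\ell^2(\Gamma)$ and $\langle x,y\rangle=\tau(y^*x)$. For matrices over $M$, the norms $\|\cdot\|_p$ refer to the trace $\Tr(x):=\sum_\iota\tau(x_{\iota\iota})$.

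Put $\mc N:=M\cap G'$. The trace preserving conditional expectation $E\colon M\to\mc N$ is the restriction of the orthogonal projection of $\ell^2(\Gamma)$ onto the vectors fixed under conjugation by $G$. So $E(\gamma)$ is the average over the $G$-class of $\gamma$ if $\gamma\in\Delta$, and $E(\gamma)=0$ otherwise. In particular, $\mc Z=E(\CC\Gamma)$ is weakly dense in $\mc N$.

Fix a left invariant mean $\m$ on $G$. We write $\m_w$ for the mean in the variable $w$ and call a subset of $G$ \emph{null} if its mean is $0$. Finite sets are null, and so are left cosets of subgroups of infinite index. For $w\in G$, let $h_w:=(w+w^{-1})/2$.

\begin{Lem}\label{Mean}
For all $a,b\in M$,
$$
\m_w\tau(ah_w)=0\quad\text{and}\quad \m_w\tau(ah_wbh_w)=\tfrac12\,\tau(E(a)E(b)).
$$
\end{Lem}

\begin{proof}
The first equality holds because $\tau(ah_w)\to0$ as $w\to\infty$. The weak mean of the vectors $wbw^{-1}\in\ell^2(\Gamma)$ is fixed under conjugation by $G$ and has the same projection to the fixed vectors as $b$. Hence it equals $E(b)$. Therefore $\tau(awbw^{-1})$ and, symmetrically, $\tau(aw^{-1}bw)$ have mean $\tau(E(a)E(b))$.

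It remains to prove that $\m_w\tau(awbw)=0$; the term $\tau(aw^{-1}bw^{-1})$ is then handled by taking adjoints. Since $|\tau(awbw)|\leqslant\|a\|_2\|b\|_2$, we may assume that $a,b\in\Gamma$. We have to show that $\Omega:=\{w\in G\mid wbw=a^{-1}\}$ is null. Let $k\in G\setminus\Delta$. If both $w$ and $kw$ are in $\Omega$ then $kwbk=wb$, that is,
$$
w(bkb^{-1})w^{-1}=k^{-1}.
$$
This confines $w$ to one left coset of the centralizer of $bkb^{-1}$ in $G$. The centralizer has infinite index, because $bkb^{-1}\notin\Delta$. Thus $\Omega\cap k^{-1}\Omega$ is null. By (\ref{FC}), there are infinitely many left translates of $\Omega$ with pairwise null intersections. Hence $\Omega$ is null.
\end{proof}

To a finite non-empty set $C\subset G$ we assign the element $c:=|C|^{-1/2}\sum_{g\in C}g$ of $\CC G$. Likewise, $c_n$ corresponds to $C_n$.

\begin{Lem}\label{Riesz}
For each finite non-empty $F\subset\Gamma$, there is a sequence of finite sets $C_n\subset G$ such that
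\begin{enumerate}
\item[(a)] the sets $Fg$, $g\in C_n$, are pairwise disjoint;
\item[(b)] $E(c_n^*c_n)=1$;
\item[(c)] there are projections $p_n\in L(G)$ with $\tau(p_n)\to0$ and $\|(1-p_n)c_n\|_2\to0$;
\item[(d)] $\|c_n^*(\gamma-E(\gamma))c_n\|_1\to0$ for each $\gamma\in F^{-1}F$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $Y:=\{\gamma-E(\gamma)\mid\gamma\in F^{-1}F\}$. Call $C$ \emph{admissible} if it satisfies (a) and $E(c^*yc)=E(y)$ for all $y\in Y\cup\{1\}$. The set $\{1\}$ is admissible. For $x\in M$, put
$$
\Phi(x):=1-\tau\bigl((1+xx^*)^{-1}\bigr),\qquad \Psi(x):=\Phi(x)+\sum_{y\in Y}\|x^*yx\|_2^2.
$$
Both quantities are positive if $x\ne0$. Take an admissible $C$ and let $c_w:=c(1+w)/\sqrt2$ for $w\in G$.

We first check that $C\cup Cw$ is admissible for all $w$ outside a null set. Apart from finitely many $w$, the sets $FC$ and $FCw$ are disjoint. Then $C\cup Cw$ satisfies (a) and corresponds to $c_w$. For $y\in Y\cup\{1\}$ and $u:=c^*yc$, we have
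$$
c_w^*yc_w=\tfrac12(u+w^{-1}uw+w^{-1}u+uw).
$$
The supports of $w^{-1}u$ and $uw$ miss $\Delta$ unless $w$ belongs to a finite union of cosets of $\Delta\cap G$, which is null by (\ref{FC}). When they miss $\Delta$, we get $E(c_w^*yc_w)=E(u)=E(y)$, as required.

Next we estimate the mean of $\Psi(c_w)$. If $y\in Y$ then $E(u)=0$, and Lemma~\ref{Mean} gives
\begin{equation}\label{L2}
\m_w\|c_w^*yc_w\|_2^2=\m_w\tau\bigl(u^*(1+h_w)u(1+h_w)\bigr)=\|u\|_2^2.
\end{equation}
Let $B:=1+cc^*$, $k_w:=ch_wc^*$ and $B_w:=1+c_wc_w^*=B+k_w$. Then $1\leqslant B_w\leqslant2B$. By the resolvent identity,
\begin{align*}
B_w^{-1}&=B^{-1}-B^{-1}k_wB^{-1}+B^{-1}k_wB_w^{-1}k_wB^{-1}\\
&\geqslant B^{-1}-B^{-1}k_wB^{-1}+\tfrac12B^{-1}k_wB^{-1}k_wB^{-1}.
\end{align*}
Set $r:=c^*c$, $a:=c^*B^{-2}c=r(1+r)^{-2}$ and $b:=c^*B^{-1}c=r(1+r)^{-1}$. Taking traces, we obtain
$$
\Phi(c_w)\leqslant\Phi(c)+\tau(ah_w)-\tfrac12\tau(ah_wbh_w).
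$$
As $b\geqslant a\geqslant0$, we have $\tau(E(a)E(b))\geqslant\tau(E(a)^2)\geqslant\tau(a)^2$. Moreover, $\Phi(c)^2=\tau(b)^2\leqslant\tau(r)\tau(a)=\tau(a)$ by the Cauchy--Schwarz inequality. Together with Lemma~\ref{Mean} and (\ref{L2}), this yields
$$
\m_w\Psi(c_w)\leqslant\Psi(c)-\tfrac14\Phi(c)^4.
$$

Consequently, starting from $C_0:=\{1\}$, we can choose admissible sets $C_{n+1}=C_n\cup C_nw_n$ with $\Psi(c_{n+1})\leqslant\Psi(c_n)-\frac18\Phi(c_n)^4$. They satisfy (a) and (b). Since $\Psi\geqslant 0$, it follows that $\Phi(c_n)\to0$ and that the norms $\|c_n^*yc_n\|_2$, $y\in Y$, are bounded.

Let $p_n$ and $q_n$ be the spectral projections of $c_nc_n^*$ and $c_n^*c_n$ for the interval $(1,\infty)$. Then $p_nc_n=c_nq_n$, and
$$
\tau(p_n)=\tau(q_n)\leqslant2\Phi(c_n),\qquad \|c_n(1-q_n)\|_2^2\leqslant2\Phi(c_n).
$$
This proves (c). Finally, for $y\in Y$,
$$
\|c_n^*yc_n\|_1\leqslant\|c_n^*yc_n\|_2\,\tau(q_n)^{1/2}+\|y\|\,\|c_n(1-q_n)\|_2\to0,
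$$
which is (d).
\end{proof}

\begin{Lem}\label{Gram}
Let $F$ and $c_n$ be as in Lemma~\ref{Riesz}. Let $(v_\iota)_{\iota\in I}$ and $(v'_\iota)_{\iota\in I}$ be finite families of elements of $\CC\Gamma$ supported on $F$. Define positive matrices $D,D'$ over $\mc N$ by $D_{\iota\kappa}:=E(v_\iota^*v_\kappa)$ and $D'_{\iota\kappa}:=E(v_\iota'^*v'_\kappa)$. Then
$$
\lim_{n\to\infty}\Bigl\|\sum_{\iota\in I}v_\iota c_nc_n^*v_\iota'^*\Bigr\|_1=\|D^{1/2}D'^{1/2}\|_1.
$$
\end{Lem}

\begin{proof}
Consider the rows $W_n:=(v_\iota c_n)_{\iota\in I}$ and $W'_n:=(v'_\iota c_n)_{\iota\in I}$. The sum in the statement is $W_nW_n'^*$. By polar decomposition, its $\|\cdot\|_1$-norm equals that of $|W_n|\,|W'_n|$. The elements $c_n$ and $r_n:=c_n^*c_n$ commute with $\mc N$. Hence (d) implies $\|W_n^*W_n-Dr_n\|_1\to0$. The Powers--St{\o}rmer inequality $\|x^{1/2}-y^{1/2}\|_2^2\leqslant\|x-y\|_1$ for positive $x,y$ (see \cite[Lemma~2.10]{H}) gives
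$$
\bigl\|\,|W_n|-D^{1/2}r_n^{1/2}\bigr\|_2\to0,
$$
and similarly for $W'_n$. All these matrices are bounded in $\|\cdot\|_2$. Therefore
$$
\|W_nW_n'^*\|_1=\|D^{1/2}D'^{1/2}r_n\|_1+o(1)=\Tr\bigl(|D^{1/2}D'^{1/2}|\,r_n\bigr)+o(1).
$$
The entries of $|D^{1/2}D'^{1/2}|$ belong to $\mc N$. So in the last expression $r_n$ can be replaced with $E(r_n)=1$.
\end{proof}

\section{Finite models of the Bernoulli action}\label{BlockSec}

Here we restate Theorem~\ref{CommTh} as an equality of two norms and construct finite configurations on which the smaller norm is nearly as large as it should be.

For a $\Gamma$-action $T$ and a normal functional $\omega$ on the algebra of bounded operators in $L^2_0(X,\mu)$, let
$$
\theta_T(\omega):=\|\omega\upharpoonright U_T(G)''\|,\qquad \theta'_T(\omega):=\|\omega\upharpoonright U_T(\mc Z)'\|.
$$
Both are $1$-Lipschitz in $\omega$, and $\theta_T\leqslant\theta'_T$ because $U_T(G)''\subset U_T(\mc Z)'$. By the Hahn--Banach and bicommutant theorems,
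\begin{equation}\label{HB}
U_T(G)'=U_T(\mc Z)''\quad\text{if and only if}\quad\theta_T=\theta'_T.
\end{equation}
Since $\Gamma$ is amenable, $\|U_T(x)\|\leqslant\|x\|$ for $x\in\CC\Gamma$. A surjective homomorphism of $C^*$-algebras maps the open unit ball onto the open unit ball. Hence, by Kaplansky's density theorem,
\begin{equation}\label{Kapl}
\theta_T(\omega)=\sup\{|\omega(U_T(x))|\mid x\in\CC G,\ \|x\|\leqslant1\}.
\end{equation}

We realize $(X,\mu)$ as $[0,1]^\Gamma$ with the product of Lebesgue measures and denote by $S$ the Bernoulli shift of $\Gamma$ on it. A map $\alpha$ from $X$ to a finite set $A$ is called \emph{elementary} if it depends only on finitely many binary digits of finitely many coordinates. Fix such a map and let
$$
\mc V:=\Bigl\{f\colon A\to\CC\Bigm| |f|\leqslant1,\ \int f\circ\alpha\,d\mu=0\Bigr\}.
$$
Fix also a functional of the form
\begin{equation}\label{omega}
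\omega(Q)=\sum_i\langle Q(f_i\circ\alpha),f'_i\circ\alpha\rangle,
\end{equation}
where the sum is finite and $f_i,f'_i\in\mc V$.

Let $F\subset\Gamma$ be finite and non-empty. The random word $(\alpha(S_\gamma x))_{\gamma\in F}$ takes its values with rational probabilities. Hence its distribution is the empirical distribution of a finite list $\pi_1,\dots,\pi_m\in A^F$, with repetitions allowed. Take any such list and any $d_1,\dots,d_m\in\Gamma$ for which the sets $Fd_s$ are pairwise disjoint. The map
$$
b\colon P:=\bigsqcup_{s=1}^mFd_s\to A,\qquad b(\gamma d_s):=\pi_s(\gamma),
$$
will be called an \emph{$F$-block}. For $f\in\mc V$, put
$$
f[b]:=|P|^{-1/2}\sum_{\gamma\in P}f(b(\gamma))\,\gamma\in\CC\Gamma.
$$
Write $\delta(\gamma,F):=|\gamma F\bigtriangleup F|/|F|$. For all $f,f'\in\mc V$ and $\gamma\in\Gamma$, we have
\begin{gather}
\|f[b]\|_2\leqslant1,\qquad\sum_{\sigma\in P}f(b(\sigma))=0,\qquad\delta(\gamma,P)\leqslant\delta(\gamma,F),\label{Block1}\\
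\bigl|\langle\gamma f[b],f'[b]\rangle-\langle U_S(\gamma)(f\circ\alpha),f'\circ\alpha\rangle\bigr|\leqslant\delta(\gamma,F).\label{Block2}
\end{gather}
Indeed, (\ref{Block1}) is immediate. The first inner product in (\ref{Block2}) is a sum over the pairs $\sigma,\gamma\sigma\in P$. The pairs lying in a common $Fd_s$ contribute exactly $1-\delta(\gamma,F)/2$ times the second inner product. The others contribute at most $\delta(\gamma,F)/2$ in absolute value.

Each block $b$ defines a normal functional on $L(G)$,
$$
\psi_b(x):=\sum_i\langle xf_i[b],f'_i[b]\rangle.
$$
We say that a statement holds for all \emph{sufficiently invariant} $F$ if there are a finite $K\subset\Gamma$ and $\eta>0$ such that it holds whenever $\max_{\gamma\in K}\delta(\gamma,F)<\eta$.

\begin{Lem}\label{Blocks}
Let $\varepsilon>0$. For each sufficiently invariant $F$, there are $F$-blocks $b_n$ and projections $p'_n\in L(G)$ such that
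$$
\lim_{n\to\infty}\|\psi_{b_n}\|>\theta'_S(\omega)-\varepsilon,\qquad\tau(p'_n)\to0,\qquad\|\psi_{b_n}-\psi_{b_n}(p'_n\cdot p'_n)\|\to0.
$$
\end{Lem}

\begin{proof}
Choose a contraction $Q\in U_S(\mc Z)'$ with $\omega(Q)=\theta'_S(\omega)$.

\emph{First step: transfer of $Q$ to the group}.
The space $L^2_0(X,\mu)$ has an orthonormal basis of product functions which $\Gamma$ permutes with finite stabilizers. Hence $U_S$ is contained in a multiple $U$ of the regular representation. Let $\mc H$ be the space of $U$, with an orthonormal basis $\{U(\sigma)e_l\mid\sigma\in\Gamma,\ l\geqslant1\}$. Extend $Q$ by zero to $\mc H$. Then $Q$ commutes with $U(\mc Z)$.

Let $\mc K:=\ell^2(\Gamma)\otimes\mc H$. The algebra $\CC\Gamma$ acts on $\mc K$ from the left and from the right through the first factor. For $q\in\Gamma/G$, denote by $\Pi_q$ the projection onto $\ell^2(q)\otimes\mc H$. Put $\xi:=|F|^{-1/2}1_F$ and write $\xi=\sum_q\bar\xi(q)\zeta_q$ with $\bar\xi(q)\geqslant0$ and unit vectors $\zeta_q\in\ell^2(q)$, $q\in\Gamma/G$. Define $J\colon\mc H\to\mc K$ and $V\colon\ell^2(\Gamma/G)\otimes\mc H\to\mc K$ by
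\begin{align*}
J\varphi&:=\sum_{\gamma\in F}\xi(\gamma)\,\gamma\otimes U(\gamma^{-1})\varphi,\\
V(1_{\{\sigma q\}}\otimes U(\sigma)e_l)&:=\sum_{\gamma\in q}\zeta_q(\gamma)\,\sigma\gamma\otimes U(\gamma^{-1})e_l.
\end{align*}
Clearly $J$ is an isometry. So is $V$, because different triples $(\sigma,q,l)$ involve disjoint sets of basis vectors on the right. Let $\bar\lambda$ be the representation of $\Gamma$ by left translations in $\ell^2(\Gamma/G)$. Then $V$ intertwines $\bar\lambda\otimes U$ with the left action of $\Gamma$, and it maps $1_{\{q\}}\otimes\mc H$ into $\Pi_q\mc K$.

Put $\widehat Q:=V(1\otimes Q)V^*$. This contraction commutes with each $\Pi_q$. A $G$-class lies in a single coset of $G$, so $1\otimes Q$ commutes with $(\bar\lambda\otimes U)(\mc Z)$. Hence $\widehat Q$ commutes with the left action of $\mc Z$. On $\Pi_{\gamma G}\mc K$, right multiplication by $z\in\mc Z$ coincides with left multiplication by $\gamma z\gamma^{-1}\in\mc Z$. Therefore $\widehat Q$ commutes with the right action of $\mc Z$ as well.

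We have $V(\bar\xi\otimes e_l)=Je_l$. For $\sigma\in\Gamma$, each of the norms $\|\bar\lambda(\sigma)\bar\xi-\bar\xi\|$ and $\|\sigma Je_l-JU(\sigma)e_l\|$ is at most $\|\sigma\xi-\xi\|=\delta(\sigma,F)^{1/2}$. Thus
$$
\|V(\bar\xi\otimes U(\sigma)e_l)-JU(\sigma)e_l\|\leqslant2\delta(\sigma,F)^{1/2}.
$$
It follows that, for any given $\varphi\in\mc H$, the norm $\|V(\bar\xi\otimes\varphi)-J\varphi\|$ is arbitrarily small if $F$ is sufficiently invariant. Let $I$ be the set of pairs $\iota=(i,q)$, where $i$ is as in (\ref{omega}) and $q$ is a coset meeting $F$. Set $\eta_\iota:=\Pi_qJ(f_i\circ\alpha)$ and $\eta'_\iota:=\Pi_qJ(f'_i\circ\alpha)$. For sufficiently invariant $F$, we obtain
\begin{equation}\label{Step1}
\Bigl|\sum_{\iota\in I}\langle\widehat Q\eta_\iota,\eta'_\iota\rangle\Bigr|=\Bigl|\sum_i\langle\widehat QJ(f_i\circ\alpha),J(f'_i\circ\alpha)\rangle\Bigr|>\theta'_S(\omega)-\varepsilon.
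\end{equation}
We fix such an $F$.

\emph{Second step: replacement of $\mc H$ with a list of words}.
Let $\pi_1,\dots,\pi_m$ be a list as in the definition of $F$-blocks. By (\ref{FC}), we can choose successively $d_1,\dots,d_m\in G$ so that
\begin{equation}\label{Far}
d_s^{-1}F^{-1}Fd_{s'}\cap\Delta=\emptyset\quad\text{for }s\ne s'.
\end{equation}
In particular, the sets $Fd_s$ are disjoint. Denote their union by $F_0$. For $\iota=(i,q)$, put
$$
v_\iota:=(m|F|)^{-1/2}\sum_{s=1}^m\sum_{\gamma\in F\cap q}f_i(\pi_s(\gamma))\,\gamma d_s,
$$
and define $v'_\iota$ in the same way with $f'_i$. Let $D$ and $D'$ be as in Lemma~\ref{Gram}. Write $\eta_\iota=\sum_\gamma\gamma\otimes\eta_\iota(\gamma)$, so that $\eta_\iota(\gamma)=|F|^{-1/2}f_i\circ\alpha\circ S_\gamma$ for $\gamma\in F\cap q$, and $\eta_\iota(\gamma)=0$ otherwise. By (\ref{Far}), the terms with $s\ne s'$ do not contribute to $E(v_\iota^*v_\kappa)$. Since $E$ is invariant under conjugation by $d_s$, the choice of the list gives
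$$
D_{\iota\kappa}=\sum_{\gamma,\gamma'}\langle\eta_\kappa(\gamma'),\eta_\iota(\gamma)\rangle\,E(\gamma^{-1}\gamma').
$$
Consequently, for all $(z_\iota)_{\iota\in I}\in\mc Z^I$,
$$
\Bigl\|\sum_\iota\eta_\iota z_\iota\Bigr\|^2=\sum_{\iota,\kappa}\tau(z_\iota^*D_{\iota\kappa}z_\kappa).
$$
So the map $(z_\iota)\mapsto\sum_\iota\eta_\iota z_\iota$ extends to a bounded operator $L^2(\mc N,\tau)^I\to\mc K$ with polar decomposition $OD^{1/2}$. This operator intertwines the right actions of the $*$-algebra $\mc Z$, and hence so does the partial isometry $O$. In the same way, the vectors $\eta'_\iota$ give an operator $O'D'^{1/2}$. The contraction $O'^*\widehat QO$ commutes with the right action of $\mc Z$ on $L^2(\mc N,\tau)^I$. As $\mc Z$ is weakly dense in $\mc N$, this contraction is a matrix over $\mc N$. Therefore
\begin{equation}\label{Step2}
\Bigl|\sum_{\iota\in I}\langle\widehat Q\eta_\iota,\eta'_\iota\rangle\Bigr|=\bigl|\Tr(D'^{1/2}O'^*\widehat QOD^{1/2})\bigr|\leqslant\|D^{1/2}D'^{1/2}\|_1.
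\end{equation}

\emph{Third step: repetition along a Riesz product}.
Apply Lemma~\ref{Riesz} to $F_0$ and define $b_n$ on $F_0C_n$ by
$$
b_n(\gamma d_sg):=\pi_s(\gamma),\qquad\gamma\in F,\ 1\leqslant s\leqslant m,\ g\in C_n.
$$
This is an $F$-block, and $f_i[b_n]=\sum_qv_{(i,q)}c_n$. The summand $v_{(i,q)}c_n$ belongs to $\ell^2(q)$, and $L(G)$ preserves each $\ell^2(q)$. Hence
$$
\psi_{b_n}(x)=\tau\Bigl(x\sum_{\iota\in I}v_\iota c_nc_n^*v_\iota'^*\Bigr),\qquad x\in L(G).
$$
The last sum lies in $\CC G$, so its $\|\cdot\|_1$-norm is $\|\psi_{b_n}\|$. Now the first assertion follows from Lemma~\ref{Gram}, (\ref{Step1}) and (\ref{Step2}).

Let $p'_n:=\bigvee_{\gamma\in F_0}\gamma p_n\gamma^{-1}$. This projection is in $L(G)$ because $G$ is normal, and $\tau(p'_n)\leqslant|F_0|\tau(p_n)\to0$. By Lemma~\ref{Riesz}(c), $\|(1-p'_n)\gamma c_n\|_2\to0$ for each $\gamma\in F_0$. Thus $(1-p'_n)f_i[b_n]$ and $(1-p'_n)f'_i[b_n]$ tend to $0$ in $\ell^2(\Gamma)$. This gives the last assertion.
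\end{proof}

\section{The commutant of a generic action}\label{GenSec}

We now assemble the blocks into actions and prove Theorem~\ref{CommTh}.

Let $\mc A_\Gamma$ be the set of $\Gamma$-actions on $(X,\mu)$. In the \emph{weak} topology, $T^{(n)}\to T$ means that
$$
\langle U_{T^{(n)}}(\gamma)\varphi,\varphi'\rangle\to\langle U_T(\gamma)\varphi,\varphi'\rangle
$$
for all $\varphi,\varphi'\in L^2_0(X,\mu)$ and $\gamma\in\Gamma$. This topology is Polish, and the words ``generic'' and ``$G_\delta$'' refer to it. Requiring the convergence to be uniform in $\gamma$, we get the stronger \emph{leash} topology (cf.\ \cite{Ti1}). It is defined by the complete metric
$$
d(T,T')+\sup_{\gamma\in\Gamma}\sum_{i,j\geqslant1}2^{-i-j}\bigl|\langle(U_T(\gamma)-U_{T'}(\gamma))\varphi_i,\varphi_j\rangle\bigr|,
$$
where $d$ is a complete metric for the weak topology and $(\varphi_i)$ is an orthonormal basis of $L^2_0(X,\mu)$. Conjugation by an element of $\Aut(X,\mu)$ is a homeomorphism for both topologies.

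Let $\mc B$ be the conjugacy class of $S$ and let $\overline{\mc B}$ be its leash closure. All actions in $\overline{\mc B}$ are mixing, since a uniform limit of functions vanishing at infinity vanishes at infinity. The conjugacy class of a free ergodic action of an amenable group is weakly dense \cite[Claim~18]{FW}. In particular, $\mc B$ is weakly dense in $\mc A_\Gamma$.

The next lemma takes the place of the pure point model of \cite{DS}.

\begin{Lem}\label{MainLem}
Let $S'\in\mc B$, let $\omega$ be a normal functional and let $\varepsilon>0$. Every leash neighborhood of $S'$ contains an action $T\in\mc B$ with $\theta_T(\omega)>\theta'_{S'}(\omega)-\varepsilon$.
\end{Lem}

\begin{proof}
After a conjugation, $S'=S$. Functions of elementary maps are dense in $L^2(X,\mu)$, and finitely many elementary maps are functions of a single one. So it suffices to treat an elementary $\alpha$ and a functional (\ref{omega}), and to find for each $t\in(0,1)$ an action $T\in\mc B$ such that
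\begin{gather}
\sup_{\gamma\in\Gamma}\ \sup_{f,f'\in\mc V}\bigl|\langle(U_T(\gamma)-U_S(\gamma))(f\circ\alpha),f'\circ\alpha\rangle\bigr|=o(1),\label{Goal1}\\
\theta_T(\omega)\geqslant\theta'_S(\omega)-o(1)\label{Goal2}
\end{gather}
as $t\to0$. Given $t$, fix an integer $k$ with $e^{-tk}\leqslant t$ and put $\eta:=t/k^3$.

\emph{First step: choice of the blocks}.
Let $K_0\subset\Gamma$ be a finite set such that $\alpha$ and $\alpha\circ S_\gamma$ are independent for $\gamma\notin K_0$. For $j=1,\dots,k$, we choose successively a finite set $F_j$ and an $F_j$-block $b_j\colon P_j\to A$, and then put $\psi_j:=\psi_{b_j}$ and $K_j:=K_{j-1}\cup P_j\cup P_jP_j^{-1}$. We require that
\begin{gather}
\delta(\gamma,F_j)<\eta\quad\text{for all }\gamma\in K_{j-1},\label{Folner}\\
\|\psi_j\|>\theta'_S(\omega)-t,\label{Big}\\
\Bigl\|\sum_{i\leqslant j}s_i\psi_i\Bigr\|\geqslant\Bigl\|\sum_{i<j}s_i\psi_i\Bigr\|+s_j\|\psi_j\|-\frac tk\quad\text{for all }s_1,\dots,s_j\in[0,1].\label{Add}
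\end{gather}
To achieve this, take $F_j$ sufficiently invariant and take for $b_j$ a far enough term of the sequence from Lemma~\ref{Blocks}. Only (\ref{Add}) needs an explanation, which is the classical disjointness argument of Kadec and Pe{\l}czy\'nski \cite{KP}. Let $p$ be the projection accompanying $b_j$. Then $\psi_j$ is as close in norm as we wish to $\psi_j(p\cdot p)$. Since $\tau(p)$ is as small as we wish, each of the previously chosen normal functionals $\psi_i$ is as close as we wish to $\psi_i((1-p)\cdot(1-p))$. The norms of two functionals supported on orthogonal corners add up, and (\ref{Add}) follows.

\emph{Second step: random towers}.
Put $\rho_j:=t/|P_j|$. Take independent sets $Z_1,\dots,Z_k\subset X$ with $\mu(Z_j)=\rho_j$ which depend only on the coordinate at $1\in\Gamma$. Then the sets $S_\gamma Z_j$, $\gamma\in\Gamma$, $1\leqslant j\leqslant k$, are jointly independent. Let
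$$
n_j:=\sum_{\gamma\in P_j}1_{S_\gamma Z_j},\qquad X_j:=\{x\in X\mid n_i(x)=0\text{ for all }i>j\}.
$$
Thus $X_0\subset X_1\subset\dots\subset X_k=X$. The variable $n_j$ is independent of $X_j$ and is binomial with mean $t$. Hence $\mu(X_0)\leqslant e^{-tk}\leqslant t$ and
$$
(t-t^2/2)\mu(X_j)\leqslant\mu(X_j\setminus X_{j-1})\leqslant t\mu(X_j).
$$
Summation over $j$ gives
\begin{equation}\label{Sum}
1-t\leqslant t\sum_{j=1}^k\mu(X_j)\leqslant1+t.
\end{equation}

Let $\chi_j:=1_{X_j}(1_{Z_j}-\rho_j)\in L^2_0(X,\mu)$. The functions $U_S(\gamma)\chi_j$, $\gamma\in\Gamma$, $1\leqslant j\leqslant k$, are pairwise orthogonal. Indeed, let $j\leqslant j'$ and $(j,\gamma)\ne(j',\gamma')$. In the product of $U_S(\gamma)\chi_j$ and $U_S(\gamma')\chi_{j'}$, the factor $1_{S_\gamma Z_j}-\rho_j$ has zero mean and is independent of the product of the other three. For $f\in\mc V$, put
$$
\widetilde f:=\sum_{j=1}^k\sum_{\gamma\in P_j}f(b_j(\gamma))\,U_S(\gamma)\chi_j.
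$$
By the orthogonality, for all $x\in\CC\Gamma$ and $f,f'\in\mc V$,
\begin{equation}\label{Model}
\langle U_S(x)\widetilde f,\widetilde{f'}\rangle=\sum_{j=1}^ks_j\langle xf[b_j],f'[b_j]\rangle,
\end{equation}
where $s_j:=|P_j|\,\|\chi_j\|_2^2=t(1-\rho_j)\mu(X_j)$. In view of (\ref{Sum}),
\begin{equation}\label{Weights}
0\leqslant s_j\leqslant t\quad\text{and}\quad\Bigl|\sum_{j=1}^ks_j-1\Bigr|\leqslant2t.
\end{equation}

\emph{Third step: construction of $T$}.
Order each $P_j$. For $x\in X_j\setminus X_{j-1}$, let $\beta(x):=b_j(\gamma)$, where $\gamma$ is the first element of $P_j$ with $x\in S_\gamma Z_j$. Let $\beta$ be constant on $X_0$. We claim that the resulting map $\beta\colon X\to A$ satisfies
\begin{equation}\label{Approx}
\|\widetilde f-f\circ\beta\|_2\leqslant3\sqrt t\quad\text{for each }f\in\mc V.
\end{equation}
To see this, put
$$
u_j:=1_{X_j}\sum_{\gamma\in P_j}f(b_j(\gamma))1_{S_\gamma Z_j}=1_{X_j}\sum_{\gamma\in P_j}f(b_j(\gamma))(1_{S_\gamma Z_j}-\rho_j).
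$$
The two expressions agree by (\ref{Block1}). The $j$-th summand of $\widetilde f$ differs from $u_j$ by
\begin{equation}\label{Diff}
\sum_{\gamma\in P_j}f(b_j(\gamma))(1_{S_\gamma X_j}-1_{X_j})(1_{S_\gamma Z_j}-\rho_j).
\end{equation}
The terms of this sum are orthogonal, again by independence. For $\gamma\in P_j$, it follows from (\ref{Block1}) and (\ref{Folner}) that
$$
\mu(S_\gamma X_j\bigtriangleup X_j)\leqslant\sum_{i>j}\rho_i\,|\gamma P_i\bigtriangleup P_i|\leqslant kt\eta.
$$
So the squared norm of (\ref{Diff}) is at most $kt^2\eta$, and $\|\widetilde f-\sum_ju_j\|_2\leqslant t(k^3\eta)^{1/2}\leqslant t$. Further, $u_j$ vanishes outside $X_j\setminus X_{j-1}$, and $|u_j-f\circ\beta|\leqslant n_j-1$ on this set. Using (\ref{Sum}), we get
$$
\Bigl\|\sum_ju_j-f\circ\beta\Bigr\|_2^2\leqslant\mu(X_0)+\sum_j\int_{X_j}n_j(n_j-1)\,d\mu\leqslant t+t^2\sum_j\mu(X_j)\leqslant3t.
$$
This proves (\ref{Approx}).

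Apply (\ref{Approx}) to $f=1_{\{a\}}-\mu(\alpha^{-1}(a))$, $a\in A$. Since $\widetilde f$ has zero mean, the measures of $\beta^{-1}(a)$ and $\alpha^{-1}(a)$ differ by at most $3\sqrt t$. Hence there is $R\in\Aut(X,\mu)$ such that $\beta\circ R=\alpha$ outside a set of measure at most $3|A|\sqrt t$. Then $\|\widetilde f\circ R-f\circ\alpha\|_2=o(1)$ uniformly in $f\in\mc V$. Define $T\in\mc B$ by $T_\gamma:=R^{-1}S_\gamma R$. As $U_T(x)(\widetilde f\circ R)=(U_S(x)\widetilde f)\circ R$, formula (\ref{Model}) yields
\begin{equation}\label{Final}
\langle U_T(x)(f\circ\alpha),f'\circ\alpha\rangle=\sum_{j=1}^ks_j\langle xf[b_j],f'[b_j]\rangle+o(1)
\end{equation}
uniformly in $f,f'\in\mc V$ and in $x\in\CC\Gamma$ with $\|x\|\leqslant1$.

\emph{Fourth step: verification}.
Take $x=\gamma$ in (\ref{Final}). If $\gamma\in K_0$ then, by (\ref{Block2}) and (\ref{Folner}), every inner product in the sum is within $\eta$ of $\langle U_S(\gamma)(f\circ\alpha),f'\circ\alpha\rangle$. If $\gamma\notin K_0$ then the latter number is $0$. In this case the $j$-th inner product vanishes when $\gamma\notin K_j$, and it is at most $\eta$ in absolute value when $\gamma\in K_{j-1}$. At most one $j$ remains, and it contributes at most $s_j\leqslant t$. In both cases (\ref{Goal1}) follows from (\ref{Weights}).

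Finally, (\ref{Kapl}), (\ref{Final}) and Kaplansky's theorem show that $\theta_T(\omega)\geqslant\|\sum_js_j\psi_j\|-o(1)$. By (\ref{Big}) and (\ref{Add}),
$$
\Bigl\|\sum_js_j\psi_j\Bigr\|\geqslant(\theta'_S(\omega)-t)\sum_js_j-t.
$$
Together with (\ref{Weights}), this gives (\ref{Goal2}).
\end{proof}

Call a subset of $\mc A_\Gamma$ \emph{large} if it is weakly residual in $\mc A_\Gamma$ and its intersection with $\overline{\mc B}$ is residual in $\overline{\mc B}$ for the leash topology. Countable intersections of large sets are large. Every $G_\delta$ containing $\mc B$ is large. This applies to the set of free actions, which is $G_\delta$ \cite{GlK}. By the Baire theorem, \emph{each large set contains a free mixing action}. Thus Theorem~\ref{CommTh} is a consequence of the following statement.

\begin{Th}\label{Large}
The set $\mc C:=\{T\in\mc A_\Gamma\mid U_T(G)'=U_T(\mc Z)''\}$ is a large $G_\delta$.
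\end{Th}

\begin{proof}
By (\ref{Kapl}), the function $T\mapsto\theta_T(\omega)$ is weakly lower semicontinuous. The function $T\mapsto\theta'_T(\omega)$ is weakly upper semicontinuous. Indeed, let $T^{(n)}\to T$ and let $Q_n\in U_{T^{(n)}}(\mc Z)'$ be contractions with $\omega(Q_n)=\theta'_{T^{(n)}}(\omega)$. For $z\in\mc Z$, the operators $U_{T^{(n)}}(z)$ and their adjoints converge strongly. Hence every weak limit point of $(Q_n)$ is a contraction in $U_T(\mc Z)'$, and so $\limsup_n\omega(Q_n)\leqslant\theta'_T(\omega)$.

It follows that the sets
$$
\mc O(\omega,\varepsilon):=\{T\in\mc A_\Gamma\mid\theta'_T(\omega)-\theta_T(\omega)<\varepsilon\}
$$
are open in both topologies. Let $S'\in\mc B$. Lemma~\ref{MainLem} provides $T^{(n)}\in\mc B$ converging to $S'$ in the leash topology, with
$$
\liminf_{n\to\infty}\theta_{T^{(n)}}(\omega)\geqslant\theta'_{S'}(\omega)\geqslant\limsup_{n\to\infty}\theta'_{T^{(n)}}(\omega).
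$$
Thus $\mc O(\omega,\varepsilon)\cap\mc B$ is leash dense in $\overline{\mc B}$ and weakly dense in $\mc A_\Gamma$. So $\mc O(\omega,\varepsilon)$ is large. By (\ref{HB}), $\mc C$ is the intersection of the sets $\mc O(\omega,1/n)$, where $n\geqslant1$ and $\omega$ runs over a countable dense set of normal functionals.
\end{proof}

\section{Actions with irreducible Koopman representation}

In this section we specialize to $\Gamma=G$ and $\mc Z=\CC$.

\begin{proof}[Proof of Theorem~\ref{MainTh}]
If $G$ is ICC then (\ref{FC}) holds and $\mc Z=\CC$. So (iii) and (iv) follow from Theorem~\ref{CommTh}. Each of them implies (ii), because a generic action is free.

Suppose that (ii) holds for an action $T$. Then $G$ is non-trivial. Assume that some $g_0\ne1$ has a finite conjugacy class $K$. By Schur's lemma, $\sum_{g\in K}U_T(g)$ is a scalar $\lambda$. This means that
$$
\sum_{g\in K}1_{T_gB}=\lambda1_B+(|K|-\lambda)\mu(B)
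$$
for each measurable $B\subset X$. Since $T_{g_0}$ is not the identity, there are sets $B$ of arbitrarily small positive measure with $T_{g_0}B\cap B=\emptyset$. On $T_{g_0}B$, the left-hand side is at least $1$, while the right-hand side is $(|K|-\lambda)\mu(B)$. This contradiction proves (i).
\end{proof}

If faithfulness is not required, we see that an amenable group has an action with irreducible Koopman representation if and only if it has an ICC quotient. For a finitely generated group, this means that it is not virtually nilpotent (a theorem of Duguid and McLain, see \cite[\S1]{FHTV}).

\begin{Cor}
Let $G$ be an amenable ICC group. For a generic $G$-action, and also for some free mixing $G$-action, each two-fold self-joining is a convex combination of the diagonal and product measures. These actions have trivial centralizer and no non-trivial proper factors.
\end{Cor}

\begin{proof}
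Let $U_T$ be irreducible. The Markov operator of a self-joining commutes with $U_T$ and hence is a scalar $\lambda$ on $L^2_0(X,\mu)$. So the joining is $\lambda$ times the diagonal measure plus $1-\lambda$ times $\mu\times\mu$. The two measures are mutually singular, whence $0\leqslant\lambda\leqslant1$. In particular, the diagonal is the only graph joining. The conditional expectation onto a factor also commutes with $U_T$, so it is $0$ or the identity on $L^2_0(X,\mu)$.
\end{proof}

The density in Theorem~\ref{MainTh}(iv) allows us to go beyond amenable groups.

\begin{Cor}\label{Resid}
Let $G$ be a non-trivial countable group in which each element $g\ne1$ has a non-trivial image in some amenable ICC quotient. Then $G$ has a free action with irreducible Koopman representation.
\end{Cor}

\begin{proof}
A subdirect product of finitely many amenable ICC groups is amenable and ICC. Hence there are normal subgroups $G_1\supset G_2\supset\cdots$ with trivial intersection and with amenable ICC quotients. Let $\mc Y$ be the closure in $\mc A_G$ of the increasing union $\bigcup_n\mc A_{G/G_n}$.

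The representation $U_T$ is irreducible if and only if $\theta_T(\omega)=\|\omega\|$ for a countable dense set of $\omega$. Formula (\ref{Kapl}) is valid for any group if $\|x\|$ stands for the norm of the full group $C^*$-algebra. So irreducibility is a $G_\delta$ property. It is dense in each $\mc A_{G/G_n}$ by Theorem~\ref{MainTh}, and hence in $\mc Y$. For $g\ne1$, the condition $\mu(\{x\mid T_gx=x\})=0$ also defines a $G_\delta$ \cite{GlK}. It is dense in $\mc A_{G/G_n}$ as soon as $g\notin G_n$, and hence in $\mc Y$. The Baire theorem in $\mc Y$ completes the proof.
\end{proof}

The hypothesis holds for non-Abelian free groups, since their free solvable quotients of derived length at least $2$ are ICC. It therefore holds for all non-Abelian fully residually free groups, such as the orientable surface groups of genus at least $2$, and for direct products of these groups. We do not know whether every ICC group, for instance $SL_3(\Z)$, has a free probability preserving action with irreducible Koopman representation.

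\section{Non-Abelian actions with homogeneous spectrum}

It remains to apply Theorem~\ref{Large} to the auxiliary group of \cite{DS}.

\begin{proof}[Proof of Theorem~\ref{HomTh}]
For $\Gamma=G$, the algebra $\mc Z$ is the center $\mc Z_G$ of $\CC G$. So Theorem~\ref{CommTh} gives the first assertion and the case $N=1$.

Let $N>1$. Put $H:=\Z^{\Z/N\Z}$ and $\Lambda:=H\rtimes\Z/N\Z$, where $\Z/N\Z$ shifts the coordinates cyclically. Let $\Gamma:=G\times\Lambda$. Then $\mc Z=\mc Z_G\otimes\CC\Lambda$. The set
$$
\mc W:=\{T\in\mc A_\Gamma\mid T_h\text{ is ergodic for each }0\ne h\in H\}
$$
is a $G_\delta$ containing $\mc B$, so it is large. By Theorem~\ref{Large}, there is a free mixing action $T\in\mc C\cap\mc W$. Its restriction to $G$ is free and mixing too.

Let $\mc D$ be the Abelian von Neumann algebra generated by $U_T(\mc Z_G)$ and $U_T(H)$. Let $u$ be the Koopman operator of the generator of $\Z/N\Z$. It normalizes $\mc D$. Since $T\in\mc C$, the commutant $\mc R:=U_T(G)'$ is the weak closure of $\sum_{i=0}^{N-1}\mc Du^i$.

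Since $T\in\mc W$, the spectral measure of $U_T\upharpoonright H$ is carried by the points of $\T^{\Z/N\Z}$ with pairwise distinct coordinates. Let $P\in\mc D$ be the spectral projection of the set of those points whose $0$-th coordinate has the least argument in $[0,2\pi)$. The projections $u^iPu^{-i}$, $0\leqslant i<N$, are pairwise orthogonal and sum to the identity. Hence the operators $u^iPu^{-j}$ form a system of $N\times N$ matrix units in $\mc R$. So $U_T\upharpoonright G$ is a sum of $N$ copies of its restriction to the range of $P$. The commutant of this restriction is $P\mc RP$. As $P\mc Du^iP=0$ for $0<i<N$, it equals the Abelian algebra $P\mc D$.
\end{proof}

We conclude by showing that (\ref{FC}) cannot be omitted from Theorem~\ref{CommTh}. Let $\Gamma=G=Q_8\times H$, where $Q_8$ is the quaternion group and now $H:=\bigoplus_{n\geqslant1}\Z/2\Z$. Suppose that a free action $T$ has a simple spectrum. The subspace on which the central involution of $Q_8$ acts as $-1$ is non-zero. It has the form $\CC^2\otimes L^2(\widehat H,\sigma)$, where $Q_8$ acts irreducibly on the first factor and $H$ acts on the second one by multiplication by real characters. Complex conjugation on $L^2_0(X,\mu)$ preserves this subspace and commutes with $U_T(G)$. Hence it has the form $j_1\otimes j_2$ there, where $j_1$ is the quaternionic structure of $\CC^2$ and $j_2\varphi=\phi\overline\varphi$ for a unimodular function $\phi$. But then its square is $-1$, which is absurd. Thus $U_T(G)'$ is non-Abelian for every free action of this group.

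\end{document}
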